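\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dive}{div}

\title[Sharp Liouville theorems and prescribed profiles]{Sharp Liouville theorems and solutions with prescribed asymptotic profile for an elliptic system modelling phase separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the entire solutions of
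\[
\Delta u_i=u_i\sum_{j\ne i}u_j^2,\qquad u_i>0\quad\text{in $\R^N$},\qquad i=1,\dots,k.
\]
Soave and Terracini proved that their growth rate is at least an exponent $d_k$, defined by the spectral minimal $k$-partitions of $\Sp^{N-1}$. We show that $d_k$ is attained for all $N,k\ge2$, that no solution is $o(|x|^{d_k})$, and that every solution of minimal growth converges at a power rate to an optimal partition. More generally, every homogeneous harmonic map into the union of $k$ half-lines is the asymptotic profile of a nonnegative entire solution. No symmetry or nondegeneracy is required. This characterizes all the blow-down limits and all the finite growth rates. For $k=2$, every nonconstant homogeneous harmonic polynomial occurs. The proofs use a monotonicity formula, a linearization around singular profiles, and topological degree.
\end{abstract}

\maketitle

\section{Introduction}

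The subject of this paper is the behaviour at infinity of the solutions of
\begin{equation}\label{system}
\Delta u_i=u_i\sum_{j\ne i}u_j^2,\qquad u_i\ge0\qquad\text{in $\R^N$},\quad i=1,\dots,k,
\end{equation}
where $N,k\ge2$. By the strong maximum principle each component is either positive or identically zero. We call $u=(u_1,\dots,u_k)$ \emph{positive} if all its components are positive. Let
\[
\mathcal L_k(\Sp^{N-1}):=\inf\max_{i=1,\dots,k}\lambda_1(\omega_i),
\]
where the infimum is over the $k$-tuples of disjoint, open and connected subsets of $\Sp^{N-1}$, and $\lambda_1$ is the first Dirichlet eigenvalue. A minimizer is called an \emph{optimal partition}. We set
\[
\gamma(t):=\sqrt{\Big(\frac{N-2}{2}\Big)^2+t}-\frac{N-2}{2},\qquad d_k:=\gamma\big(\mathcal L_k(\Sp^{N-1})\big).
\]
Soave and Terracini \cite[Theorem 1.1]{ST} proved that if a positive solution satisfies $|u(x)|\le C(1+|x|^d)$, then $d\ge d_k$. Our first result determines the minimal growth exactly.

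\begin{theorem}\label{thm: sharp}
Let $N,k\ge2$.
\begin{itemize}
\item[($i$)] There is a positive solution of \eqref{system} with $|u(x)|\le C(1+|x|^{d_k})$ in $\R^N$.
\item[($ii$)] Every positive solution of \eqref{system} satisfies
\[
\liminf_{r\to+\infty}\frac1{r^{N-1+2d_k}}\int_{\pa B_r}|u|^2>0.
\]
In particular, a solution which is $o(|x|^{d_k})$ has a vanishing component.
\end{itemize}
\end{theorem}

Point ($i$) is a special case of a converse to the blow-down theorem of \cite{ST}. To state it, let
\[
\Sigma:=\{y\in[0,+\infty)^k:\ y_iy_j=0\text{ for }i\ne j\},\qquad \hat y_i:=y_i-\sum_{j\ne i}y_j\quad(y\in\R^k).
\]

\begin{definition}
A \emph{profile of degree $d>0$} is a nonzero, locally Lipschitz, $d$-homogeneous map $v:\R^N\to\Sigma$ such that $\Delta v_i\ge0$ and $\Delta\hat v_i\le0$ in the sense of distributions, for every $i$. It is \emph{full} if no component vanishes identically.
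\end{definition}

These are the differential inequalities of Conti, Terracini and Verzini. They say that $v$ is an energy minimizing harmonic map into the tree $\Sigma$, see \cite{WZ,OV}.

\begin{theorem}\label{thm: realization}
Let $N,k\ge2$, and let $v$ be any profile, of degree $d$. There exist a solution $u$ of \eqref{system} and constants $C,\delta>0$ such that
\begin{equation}\label{asymptotic}
|u(x)-v(x)|\le C(1+|x|)^{d-\delta}\qquad\text{for every $x\in\R^N$}.
\end{equation}
Moreover, $u_i>0$ if and only if $v_i\not\equiv0$.
\end{theorem}

Before drawing consequences, we review the earlier work. System \eqref{system} describes the interface between strongly repelling Bose--Einstein condensates \cite{BLWZ}. Berestycki, Terracini, Wang and Wei \cite{BTWW} constructed planar solutions with dihedral symmetry and growth rate $hk/2$, for every integer $h\ge1$. Soave and Zilio \cite{SZ2} constructed solutions in any dimension which are equivariant under a subgroup of $O(N)$ permuting the components transitively. Their growth rate is the value of an equivariant partition problem. These results give Theorem \ref{thm: sharp}-($i$) for $N=2$ and for $k=2,3$, where a symmetric optimal partition is known. In general no such partition is known to exist, and to our knowledge the sharpness of the bound $d\ge d_k$ was open. For $k=2$, point ($ii$) follows from K.~Wang's classification of the solutions with linear growth \cite{Wa,Wa2}.

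Given a solution $u$, let
\[
H(r):=\frac1{r^{N-1}}\int_{\pa B_r}|u|^2,\qquad
\mathcal N(r):=\frac{r^{2-N}}{H(r)}\int_{B_r}\Big(|\nabla u|^2+\sum_{i<j}u_i^2u_j^2\Big).
\]
We shall use the following facts from \cite[Theorems 1.4 and 1.8, Propositions 1.5 and 1.6, Remark 2, Section 2.1]{ST}. The inequality $\Delta\hat v_i\le0$ for the limits is due to Dancer, Wang and Zhang \cite{DWZ}.

\begin{thmx}\label{thm: ST}
Let $u$ be a positive solution of \eqref{system}. Then $\mathcal N$ is non-decreasing, and $H(r)/r^{2\mathcal N(r_0)}$ is non-decreasing for $r\ge r_0$. The \emph{growth rate} $d:=\mathcal N(+\infty)$ is at least $d_k$, and it is finite if and only if $u$ has algebraic growth. In this case:
\begin{itemize}
\item $\log H(r)/\log r\to2d$ as $r\to+\infty$;
\item the \emph{blow-down family} $\{u(R\,\cdot)/H(R)^{1/2}\}_{R\ge1}$ is locally uniformly bounded;
\item along any sequence $R\to+\infty$, a subsequence converges in $C^0_\loc$ and in $H^1_\loc$ to a full profile $v$ of degree $d$.
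\end{itemize}
If $d=d_k$, the sets $\{v_i>0\}\cap\Sp^{N-1}$ form an optimal partition.
\end{thmx}

Theorem \ref{thm: realization} shows that there is no other restriction on the limits.

\begin{corollary}\label{cor: range}
Consider the positive solutions of \eqref{system} with algebraic growth.
\begin{itemize}
\item[($i$)] Their blow-down limits are exactly the full profiles with $\int_{\Sp^{N-1}}|v|^2=1$. Their growth rates are exactly the degrees of the full profiles.
\item[($ii$)] If $k=2$, for every nonconstant homogeneous harmonic polynomial $\Psi$ there is a solution satisfying \eqref{asymptotic} with $v=(\Psi^+,\Psi^-)$.
\item[($iii$)] If $N=2$ and $k\ge3$, the set of growth rates is $\{m/2:\ m\in\mathbb N,\ m\ge k\}$.
\end{itemize}
\end{corollary}

For instance, ($ii$) applies to $x_1^2+x_2^2-2x_3^2$, which no isometry maps to its opposite, and ($iii$) gives planar solutions with three components and growth rate $2$. These are outside the scope of the equivariant constructions. The analogue of ($ii$) was known for the Lotka--Volterra system $\Delta u_1=\Delta u_2=u_1u_2$, where $u_1-u_2$ is harmonic; see \cite{CTV} and the discussion in \cite{BTWW}.

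\subsection{Notation and further results}

\begin{itemize}
\item $\Sp:=\Sp^{N-1}=\pa B_1$, and $\|\cdot\|$ is the norm of $L^2(\Sp)$.
\item Given $d>0$, we put $\kappa:=2d+N-2$, $\lambda:=d(d+N-2)$ and $u_r(x):=r^{-d}u(rx)$. The letters $i,j,l$ are used for components.
\item $P(y):=\sum_{i<j}y_i^2y_j^2$.
\item For $p\in\R^N$, $T(p):=|p|^2I-2p\otimes p$. For a vector valued $U$, $T(\nabla U):=\sum_iT(\nabla U_i)$.
\end{itemize}

Theorem \ref{thm: sharp}-($ii$) is deduced from a description of the solutions of minimal growth.

\begin{theorem}\label{thm: minimal}
Let $u$ be a positive solution of \eqref{system} with growth rate $d=d_k$. Then \eqref{asymptotic} holds for some $C,\delta>0$ and some full profile $v$ of degree $d_k$. In particular, the blow-down limit is unique, and the sets $\{v_i>0\}\cap\Sp$ form an optimal partition.

Conversely, for every optimal partition $(\omega_1,\dots,\omega_k)$ there is such a solution for which $v_i|_\Sp$ is a first eigenfunction of $\omega_i$, $i=1,\dots,k$.
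\end{theorem}

Two questions are not settled here. We do not compute $\mathcal L_k(\Sp^{N-1})$ or list the profiles for $N\ge3$; even the value of $\mathcal L_4(\Sp^2)$ is only conjectured \cite{HHT2}. We also do not prove that the blow-down limit is unique for every solution with growth rate larger than $d_k$.

To prove Theorem \ref{thm: realization}, we solve Dirichlet problems in large balls. The boundary data are perturbations of $v$ along the finitely many modes of degree smaller than $d$, and a degree argument selects a perturbation for which these modes vanish on a fixed sphere. The solutions so obtained need not be minimizers, and $v$ may be singular. The required estimates come from stationarity and from the sign of an energy of Weiss type \cite{We}.

Several ingredients have precedents. Treating low and high modes separately near a cone is classical for minimal surfaces \cite{CHS}. Two-valued harmonic functions are used by De Silva, Savin and Shahgholian \cite{DSS} to linearize minimizing maps at the tetrahedral cone, and the corresponding operator on the sphere is the partition Laplacian studied in \cite{BCCM}. Ognibene and Velichkov \cite{OV2} obtained rates of convergence at triple junctions of minimizing maps by an epiperimetric inequality. Lemma \ref{lem: ball} uses the planar unfolding behind the Poincar\'e inequality for maps into trees, as in \cite{IN}. A different comparison between partitions of the disc and of the sphere is due to Sundqvist \cite{Su}.

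\subsection*{Structure of the paper}
Section \ref{sec: prel} contains the monotonicity formula, the properties of profiles and the decay estimates. Theorem \ref{thm: realization} and Corollary \ref{cor: range} are proved in Section \ref{sec: existence}. Theorems \ref{thm: minimal} and \ref{thm: sharp} are proved in Section \ref{sec: minimal}.

\section{Preliminaries}\label{sec: prel}

We fix $d>0$. Rescaled solutions of \eqref{system} satisfy
\begin{equation}\label{beta system}
\Delta U_i=\beta U_i\sum_{j\ne i}U_j^2,\qquad U_i\ge0,
\end{equation}
with $\beta>0$. We introduce the functionals
\[
W_\beta(U):=\int_{B_1}\big(|\nabla U|^2+\beta P(U)\big)-d\|U\|^2,\qquad
F(f):=\int_\Sp\big(|\nabla_\theta f|^2-\lambda|f|^2\big).
\]
We apply $W_0$ and $F$ also to scalar functions. Note that $\kappa W_0(r^df(\theta))=F(f)$.

\subsection{A monotonicity formula}

Let $u$ solve \eqref{system} in $B_R$. Then $u_r$ solves \eqref{beta system} with $\beta=\beta_r:=r^{2d+2}$, and we define
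\[
w(r):=-W_{\beta_r}(u_r)=d\|u_r\|^2-r^{-\kappa}\int_{B_r}\big(|\nabla u|^2+P(u)\big).
\]

\begin{lemma}\label{lem: weiss}
For $0<r<r'<R$,
\begin{align}
-rw'(r)&\ge2\|\pa_\nu u_r-du_r\|^2,\label{weiss}\\
\|u_r-u_{r'}\|^2&\le\tfrac12\log(r'/r)\,\big(w(r)-w(r')\big).\label{drift}
\end{align}
Suppose that $u\in C(\overline{B_R})$ and that $f:=u_R|_\Sp$ is Lipschitz and $\Sigma$-valued. Then $w$ is continuous up to $R$, \eqref{drift} holds for $r'=R$, and $\kappa w(R)\ge-F(f)$.
\end{lemma}

\begin{proof}
Let $\dot u:=r\pa_ru_r$, which equals $\pa_\nu u_r-du_r$ on $\Sp$. Differentiating the first expression of $w$ and using the equation, we find
\[
-rw'=2\|\dot u\|^2+(2d+2)\beta_r\int_{B_1}P(u_r).
\]
This gives \eqref{weiss}, and \eqref{drift} follows by the Cauchy--Schwarz inequality. Differentiating the second expression, we find
\[
-rw'=\kappa w+F(u_r)+\beta_r\int_\Sp P(u_r)+\|\dot u\|^2.
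\]
Hence $\kappa w(r)\ge-F(u_r)-\beta_r\int_\Sp P(u_r)$. Under the last assumption, $u_R$ is the harmonic extension of $f$ plus a $C^1(\overline{B_1})$ function vanishing on $\Sp$. So $u\in H^1(B_R)$, and $u_r|_\Sp\to f$ uniformly and in $H^1(\Sp)$ as $r\uparrow R$. Since $P(f)=0$, the conclusion follows.
\end{proof}

Summing \eqref{drift} over the radii $r,er,e^2r,\dots$, we see that for $\delta>0$
\begin{equation}\label{summed drift}
0\le w(s)\le As^{-2\delta}\ \text{ on $[r,r']$}\quad\Longrightarrow\quad\|u_r-u_{r'}\|\le C_\delta A^{1/2}r^{-\delta}.
\end{equation}

\subsection{Segregated configurations}

Let $v$ be a profile of degree $d$. We write $g:=v|_\Sp$, $\Omega_i:=\{v_i>0\}$ and $Z:=\{v=0\}$. Since $\hat v_i=v_i$ in $\Omega_i$, the function $v_i$ is harmonic there. The next statement collects results of Caffarelli and Lin \cite{CL}, Tavares and Terracini \cite{TT} and, for the finiteness of the measure, Alper \cite{Al}; see also \cite{OV}.

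\begin{thmx}\label{thm: structure}
There is a closed cone $\mathcal S\subset Z$, containing $0$ and with locally finite $\mathcal H^{N-2}$ measure, with the following property. Each point of $\R^N\setminus\mathcal S$ has a neighbourhood $O$ in which
\[
v_i=h^+,\qquad v_j=h^-,\qquad v_l=0\quad(l\ne i,j)
\]
for some $i\ne j$ and some harmonic function $h$ with $\nabla h\ne0$.
\end{thmx}

We call $(O,h)$ a \emph{chart}. (At a point of $\Omega_i$ one takes $h=v_i$; its gradient is nonzero by Euler's identity.) The set $Z\setminus\mathcal S$ is the disjoint union of the smooth hypersurfaces $\Gamma_{ij}$ separating $\Omega_i$ from $\Omega_j$. In particular $Z$ is negligible in $\R^N$, and $Z\cap\Sp$ is negligible in $\Sp$. The set $\mathcal S\cap\Sp$ is empty if $N=2$ and has finite $\mathcal H^{N-3}$ measure if $N\ge3$. Hence it has zero $H^1$-capacity in $\Sp$.

We also need the extremality conditions for optimal partitions \cite[Theorem 3.4]{HHT1}. For their use on spheres see \cite{HHT2}, \cite[Section 8]{TT} and \cite[Section 4]{ST}.

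\begin{thmx}\label{thm: partitions}
Optimal partitions exist. If $(\omega_1,\dots,\omega_k)$ is one of them and $\varphi_i>0$ is a first eigenfunction of $\omega_i$, extended by zero, then $r^{d_k}(a_1\varphi_1,\dots,a_k\varphi_k)$ is a profile for suitable $a_i\ge0$.
\end{thmx}

This profile is full, because its zero set is negligible.

For an $\R^k$-valued function $z$, we define almost everywhere the scalar function
\[
\phi[z]:=\hat z_i-v_i\quad\text{in $\Omega_i$},\qquad i=1,\dots,k.
\]
It depends affinely on $z$, and $|\phi[z]-\phi[z']|\le\sqrt k\,|z-z'|$. If $z$ is $\Sigma$-valued, then
\begin{equation}\label{distance}
|\phi[z]|=\sum_i|z_i-v_i|.
\end{equation}
The nonnegative measures $\mu_l:=-\Delta\hat v_l$ are supported in $Z$. Near $\Gamma_{ij}$ we have $\mu_i=\mu_j=0$, while $\mu_l=2|\nabla h|\,\mathcal H^{N-1}|_{\Gamma_{ij}}$ for $l\ne i,j$.

\begin{lemma}\label{lem: identity}
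Let $z\in H^1(B_1)\cap C(\overline{B_1})$ be $\Sigma$-valued, and let $\phi=\phi[z]$. Then
\[
W_0(z)=\int_{B_1\setminus Z}|\nabla\phi|^2-d\|\phi\|^2+2\sum_l\int_{B_1}z_l\,d\mu_l.
\]
\end{lemma}

\begin{proof}
Let $B(f,f'):=\int_{B_1}\nabla f\cdot\nabla f'-d\int_\Sp ff'$. Since $\pa_\nu\hat v_l=d\hat v_l$ on $\Sp$, Green's formula gives
\[
\sum_iB(v_i,\hat z_i)=\sum_lB(\hat v_l,z_l)=\sum_l\int_{B_1}z_l\,d\mu_l.
\]
The choice $z=v$ shows that $W_0(v)=0$. For every $i$ we have $|z|=|\hat z_i|$ and $|\nabla z|=|\nabla\hat z_i|$ almost everywhere. We write $\hat z_i=v_i+\phi$ in $\Omega_i$, expand the squares and sum over $i$.
\end{proof}

\subsection{Decay estimates}

We say that $U$ has \emph{overlap at most $\eta$} in a set if $\min\{U_i,U_j\}\le\eta$ there for all $i\ne j$. Sharper interior estimates than the next one are known, but we also need it up to the boundary.

\begin{lemma}\label{lem: overlap}
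There is $\alpha=\alpha(N)>0$ with the following property. Let $\beta\ge1$, and let $U$ solve \eqref{beta system} in $B_1$ with $|U|\le L$.
\begin{itemize}
\item[($i$)] $U$ has overlap at most $C\beta^{-\alpha}$ in $B_{1/2}$.
\item[($ii$)] If $U\in C(\overline{B_1})$ and $U|_\Sp$ is $\Sigma$-valued and $L$-Lipschitz, then $U$ has overlap at most $C\beta^{-\alpha}$ in $\overline{B_1}$.
\end{itemize}
The constant $C$ depends only on $N$ and $L$.
\end{lemma}

\begin{proof}
We first estimate $m:=\min\{U_i(0),U_j(0)\}$, for any $\beta>0$. Assume that $m>0$, and let $M_l(s):=\sup_{B_s}U_l$ for $s\le1$. Testing the $i$-th equation with a cut-off function, we obtain
\[
\beta\int_{B_{s/2}}U_iU_j^2\le Cs^{N-2}M_i(s).
\]
If each of the sets $\{U_l>M_l(s)/2\}$, $l=i,j$, fills two thirds of $B_{s/2}$, then they share one third of it, and therefore $\beta s^2m^2\le\beta s^2M_j(s)^2\le C_1$.

So, when $\beta s^2m^2>C_1$, we have $U_l\le M_l(s)/2$ on one third of $B_{s/2}$ for $l=i$ or for $l=j$. The mean value inequality on the balls $B_{3s/4}(x)$, $x\in B_{s/4}$, then gives
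\[
M_i(s/4)M_j(s/4)\le16^{-a}M_i(s)M_j(s),\qquad a=a(N)>0.
\]
Let $p\ge0$ be the first integer with $\beta16^{-p}m^2\le C_1$. By iteration,
\[
m^2\le L^216^{-ap}\le L^2\big(C_1/(\beta m^2)\big)^a,
\]
that is, $m\le C\beta^{-\alpha_0}$ with $\alpha_0=a/(2+2a)$.

By scaling, the overlap at distance $\rho$ from $\Sp$ is at most $C(\beta\rho^2)^{-\alpha_0}$. This proves ($i$). In case ($ii$), each $U_l$ lies below the harmonic extension of its boundary values, which is bounded in $C^{0,1/2}(\overline{B_1})$. So the overlap is also at most $C\rho^{1/2}$. We use the first bound for $\rho\ge\beta^{-1/4}$ and the second one otherwise.
\end{proof}

\begin{lemma}\label{lem: truncation}
Let $\rho\ge1$, and let $U\in H^1(B_\rho)\cap C(\overline{B_\rho})$ solve \eqref{beta system}, with $|U|\le L$ and overlap at most $\eta\le1$. Then $z_i:=(U_i-\eta)^+$ defines a $\Sigma$-valued map, and $W_0(z)\le W_\beta(U)+C\eta$. Moreover, for $K\Subset B_\rho$ and $X\in C_c^\infty(B_\rho;\R^N)$,
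\[
\int_K\big(|\nabla(U-z)|^2+\beta P(U)\big)\le C_K\eta,\qquad
\Big|\int T(\nabla z):DX\Big|\le C_X\eta.
\]
The constants do not depend on $\beta$ or $\eta$.
\end{lemma}

\begin{proof}
The first two assertions follow from $|\nabla z|\le|\nabla U|$ and $0\le U_i-z_i\le\eta$. As $U_i$ is bounded and subharmonic, $\int_K\Delta U_i\le C_K$. We have $\beta U_i^2U_j^2\le\eta(\Delta U_i+\Delta U_j)$, which bounds the integral of $\beta P(U)$. For a cut-off function $\zeta$, we multiply $\Delta U_i$ by $\zeta^2(\eta-U_i)^+$, integrate by parts and use Young's inequality:
\[
\frac12\int_{\{U_i<\eta\}}\zeta^2|\nabla U_i|^2\le\eta\int\zeta^2\Delta U_i+2\eta^2\int|\nabla\zeta|^2\le C\eta.
\]
Finally, for smooth $f$,
\begin{equation}\label{stress}
\dive T(\nabla f)=-2\Delta f\,\nabla f.
\end{equation}
Hence $T(\nabla U)+\beta P(U)I$ is divergence free. Since $T(\nabla U)=T(\nabla z)+T(\nabla(U-z))$ almost everywhere, the last estimate follows.
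\end{proof}

\begin{lemma}\label{lem: pointwise}
If $u$ solves \eqref{system}, $v$ is a profile of degree $d$, and $\|u_r-v\|\le Cr^{-\delta}$ for large $r$, then \eqref{asymptotic} holds with a smaller $\delta>0$.
\end{lemma}

\begin{proof}
By subharmonicity, the $u_r$ are uniformly bounded in $B_4$ for large $r$. Bounded solutions of \eqref{beta system} are locally Lipschitz, uniformly in $\beta$ \cite{SZ1}. We interpolate between the Lipschitz bound and the $L^2$ bound for $u_r-v$ in $B_2\setminus B_1$.
\end{proof}

\section{Solutions with a prescribed asymptotic profile}\label{sec: existence}

In this section $v$ is a fixed profile of degree $d$, and constants may depend on $v$.

\subsection{The linearized problem}

Let $V$ be the Hilbert space of the functions $f$ on $\Sp$ such that $\sgn(h)f\in H^1_\loc(O\cap\Sp)$ for every chart $(O,h)$, and
\[
\int_{\Sp\setminus Z}\big(f^2+|\nabla_\theta f|^2\big)<+\infty.
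\]
Let $\mathcal D\subset V$ consist of the functions that vanish near $\mathcal S$ and for which $\sgn(h)f$ extends smoothly in every chart.

The space $\mathcal D$ is dense in $V$. Indeed, by symmetric truncation it is enough to approximate a bounded $f$. Since $\mathcal S\cap\Sp$ has zero capacity, we can multiply $f$ by cut-off functions that vanish near $\mathcal S$ and tend to $1$ in $H^1(\Sp)$. We then use a partition of unity and mollify in the charts.

It follows that $|f|\in H^1(\Sp)$, with $|\nabla_\theta|f||=|\nabla_\theta f|$, for every $f\in V$. A bounded sequence in $V$ is thus relatively compact in $L^2_\loc(\Sp\setminus Z)$ and has equi-integrable squares. So $V$ embeds compactly in $L^2(\Sp)$.

The Dirichlet form on $V$ therefore has eigenvalues $0\le\lambda_{(1)}\le\lambda_{(2)}\le\dots\to+\infty$, with eigenfunctions $Y_p$ forming an orthonormal basis of $L^2(\Sp)$. Put $\gamma_p:=\gamma(\lambda_{(p)})$. Let $n$ be the number of indices with $\gamma_p<d$, and choose $b>0$ with $\gamma_p\le d-b$ for $p\le n$. For $f:\Sp\to\R^k$, set
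\[
a_p(f):=\int_\Sp\phi[f]\,Y_p,\qquad a(f):=(a_1(f),\dots,a_n(f))\in\R^n.
\]
By Bessel's inequality,
\begin{equation}\label{bessel}
|a(f)-a(f')|^2\le k\|f-f'\|^2.
\end{equation}

\begin{lemma}\label{lem: linearization}
Let $\eps_m\to0^+$, and let $z^m\in H^1(B_1)\cap C(\overline{B_1})$ be $\Sigma$-valued maps such that
\[
\|z^m-v\|\le C\eps_m,\qquad W_0(z^m)\le C\eps_m^2,\qquad\int T(\nabla z^m):DX=o(\eps_m)
\]
for every $X\in C_c^\infty(B_1;\R^N)$. Then, along a subsequence, there are numbers $c_p$ such that
\begin{equation}\label{modes}
\eps_m^{-1}a_p(z^m_s)\to c_ps^{\gamma_p-d}\qquad\text{locally uniformly for $s\in(0,1]$},
\end{equation}
and
\begin{equation}\label{liminf}
\liminf_{m\to\infty}\eps_m^{-2}W_0(z^m)\ge-\sum_{p\le n}(d-\gamma_p)c_p^2.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1) Compactness.} Let $\phi_m:=\phi[z^m]/\eps_m$. By Lemma \ref{lem: identity},
\begin{equation}\label{bounds}
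\|\phi_m\|^2+\int_{B_1\setminus Z}|\nabla\phi_m|^2\le C,\qquad\sum_l\int_{B_1}z^m_l\,d\mu_l\le C\eps_m^2.
\end{equation}
By \eqref{distance}, $|\phi_m|$ belongs to $H^1(B_1)$, and it is bounded there. Along a subsequence, $\phi_m\rightharpoonup\phi$ in $H^1(\Omega_i\cap B_1)$ for every $i$. The traces on $\Sp$ converge in $L^2_\loc(\Sp\setminus Z)$. As the traces of $|\phi_m|$ are relatively compact in $L^2(\Sp)$, we get $\phi_m\to\phi$ in $L^2(\Sp)$. By Lemma \ref{lem: identity} again,
\begin{equation}\label{lsc}
\liminf_{m\to\infty}\eps_m^{-2}W_0(z^m)\ge\int_{B_1\setminus Z}|\nabla\phi|^2-d\|\phi\|^2.
\end{equation}
The sets $\Omega_i$ are cones, so the functions $s\mapsto\int_\Sp\phi_m(s\theta)Y_p(\theta)$ are bounded in $H^1_\loc((0,1])$. They converge locally uniformly to $f_p(s):=\int_\Sp\phi(s\theta)Y_p(\theta)$.

\emph{Step 2) In every chart $O\subset B_1$, the function $\tilde\phi:=\sgn(h)\phi$ is harmonic.} The two traces of $\phi_m$ on $\Gamma_{ij}$ have sum
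\[
\eps_m^{-1}(\hat z^m_i+\hat z^m_j)=-2\eps_m^{-1}\sum_{l\ne i,j}z^m_l.
\]
By \eqref{bounds} and the expression of $\mu_l$, this tends to $0$ in $L^1_\loc(\Gamma_{ij}\cap B_1)$. Hence $\tilde\phi\in H^1_\loc(O)$.

Since $z^m$ is $\Sigma$-valued, $T(\nabla z^m)=T(\nabla\hat z^m_l)$ for every $l$. We take $l=i$ where $h>0$ and $l=j$ where $h<0$, and obtain
\[
T(\nabla z^m)=T\big(\nabla h+\eps_m\sgn(h)\nabla\phi_m\big)\qquad\text{a.e. in $O$}.
\]
Let $X\in C_c^\infty(O;\R^N)$. The map $T$ is quadratic, and $\int T(\nabla h):DX=0$. Dividing the last assumption of the lemma by $\eps_m$ and passing to the limit, we find
\[
\int T'(\nabla h)[\nabla\tilde\phi]:DX=0.
\]
On the other hand, linearizing \eqref{stress} at the harmonic function $h$ gives
\[
\int T'(\nabla h)[\nabla f]:DX=-2\int\nabla f\cdot\nabla(X\cdot\nabla h)
\]
for smooth $f$, and by density for $f\in H^1_\loc(O)$. Since $\nabla h\ne0$, every test function has the form $X\cdot\nabla h$. Thus $\tilde\phi$ is harmonic.

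\emph{Step 3) Separation of variables.} By Step 2, $\phi(s\,\cdot)\in V$ for almost every $s$. Moreover, $\int\nabla\phi\cdot\nabla(\zeta(|x|)\psi(x/|x|))=0$ for $\zeta\in C_c^\infty(0,1)$ and $\psi\in\mathcal D$. By density we may take $\psi=Y_p$, so that
\[
f_p''+\frac{N-1}{s}f_p'-\frac{\lambda_{(p)}}{s^2}f_p=0.
\]
The energy of $\phi$ is finite, which excludes the solution that is singular at $0$. Hence $f_p(s)=c_ps^{\gamma_p}$. This is \eqref{modes}, because $\phi[z_s](\theta)=s^{-d}\phi[z](s\theta)$. The right hand side of \eqref{lsc} equals $\sum_p(\gamma_p-d)c_p^2$, and \eqref{liminf} follows.
\end{proof}

\subsection{The boundary data}

\begin{lemma}\label{lem: data}
There exist $\sigma_0,c>0$, an invertible $n\times n$ matrix $A$, and uniformly Lipschitz maps $g^\sigma:\Sp\to\Sigma$, depending continuously in $H^1(\Sp)\cap C(\Sp)$ on $\sigma\in\R^n$, $|\sigma|\le\sigma_0$, such that
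\[
\|g^\sigma-g\|\le C|\sigma|,\qquad a(g^\sigma)=A\sigma,\qquad F(g^\sigma)\le-c|\sigma|^2.
\]
If $g_l\equiv0$, then $g^\sigma_l\equiv0$.
\end{lemma}

\begin{proof}
Choose $\psi_1,\dots,\psi_n\in\mathcal D$ close in $V$ to $Y_1,\dots,Y_n$, and put $\psi:=\sum_p\sigma_p\psi_p$. Then the matrix $A_{pq}:=\int_\Sp Y_p\psi_q$ is invertible, and $F(\psi)\le-c|\sigma|^2$.

Let $K\Subset\Sp\setminus\mathcal S$ be the union of the supports of the $\psi_p$. The sets $K\cap\Gamma_{ij}$, $i<j$, are compact and disjoint. Choose disjoint open neighbourhoods $O_{ij}\subset\Sp$ of them, covered by charts with $h=v_i-v_j$. We define $g^\sigma$ by
\begin{align*}
g^\sigma_i&=(h+\sgn(h)\psi)^+,\quad g^\sigma_j=(h+\sgn(h)\psi)^-&&\text{in $O_{ij}$},\\
g^\sigma_i&=g_i+\psi&&\text{in the rest of $\Omega_i\cap\Sp$},
\end{align*}
all the remaining values being zero. Here $\sgn(h)\psi$ stands for its smooth extension. On $K\setminus\bigcup O_{ij}$ the function $|g|$ has a positive lower bound. So, for small $\sigma$, the two rules agree near $\pa O_{ij}$ and define a Lipschitz $\Sigma$-valued map. By construction $\phi[g^\sigma]=\psi$, which gives the first two properties.

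Let $z:=r^dg^\sigma$. On $Z$, the map $z$ vanishes outside the cones over the sets $O_{ij}$. In such a cone, $\mu_i=\mu_j=0$ and $z_l=0$ for $l\ne i,j$. Hence $\int z_l\,d\mu_l=0$ for all $l$, and Lemma \ref{lem: identity} gives $F(g^\sigma)=F(\psi)$.
\end{proof}

\subsection{The a priori estimate}

With $\alpha$ as in Lemma \ref{lem: overlap}, fix $\delta>0$ such that
\begin{equation}\label{delta}
\delta<\alpha,\qquad\tfrac k2\big(e^{2\delta}-1\big)<b.
\end{equation}
For $1\le\tau\le R$, we consider the pairs $(\sigma,u)$, with $|\sigma|\le\sigma_0$ and $u\in C(\overline{B_R};\R^k)$, which solve
\begin{equation}\label{problem}
\text{$u$ satisfies \eqref{system} in $B_R$},\qquad u_R=g^\sigma\ \text{ on $\Sp$},\qquad a(u_\tau)=0.
\end{equation}
By Lemmas \ref{lem: weiss} and \ref{lem: data}, every such pair satisfies
\begin{equation}\label{sign}
w(r)\ge w(R)\ge c|\sigma|^2/\kappa\ge0\qquad\text{for $0<r\le R$}.
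\end{equation}
Let
\[
M:=\max_{\tau\le r\le R}r^{2\delta}w(r).
\]
If $M\le1$, then \eqref{sign} and \eqref{summed drift} give
\begin{equation}\label{close}
|\sigma|\le CR^{-\delta},\qquad\|u_r-v\|\le Cr^{-\delta}\quad\text{for $\tau\le r\le R$},
\end{equation}
where $C$ depends only on $v$ and $\delta$.

\begin{proposition}\label{prop: a priori}
There is $r_0\ge1$ such that, for $r_0\le\tau\le R$, every solution of \eqref{problem} has $M\ne1$. If moreover $\tau=R$, then $M<1$.
\end{proposition}

\begin{proof}
By the maximum principle and Lemma \ref{lem: overlap}-($ii$), $u_R$ is bounded uniformly in $R$, and has overlap at most $\eta=CR^{-2\alpha}$ in $\overline{B_1}$.

Let first $\tau=R$. Then $A\sigma=0$, so $u_R=g$ on $\Sp$. Let $z$ be the truncation of $u_R$ given by Lemma \ref{lem: truncation}. Since $|\phi[z]|\le\eta$ on $\Sp$, Lemma \ref{lem: identity} yields $W_0(z)\ge-C\eta^2$. Hence $w(R)\le C\eta$, which is less than $R^{-2\delta}$ for large $R$.

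Suppose now that there are solutions $(\sigma_m,u^m)$, with parameters $R_m\ge\tau_m\to+\infty$, for which $M=1$. Let the maximum be attained at $r_m\in[\tau_m,R_m]$, and put
\[
\eps_m:=r_m^{-\delta},\qquad U^m:=(u^m)_{r_m}.
\]
We claim that, in $\overline{B_1}$, the maps $U^m$ are uniformly bounded and have overlap at most $\eta_m:=Cr_m^{-2\alpha}$. If $4r_m>R_m$, this follows from the first paragraph. Otherwise, \eqref{close} at radius $4r_m$ and subharmonicity bound $U^m$ in $B_2$, and we apply Lemma \ref{lem: overlap}-($i$) after rescaling.

By \eqref{delta}, $\eta_m=o(\eps_m^2)$. Let $z^m$ be the truncation of $U^m$ at level $\eta_m$. By \eqref{close} and Lemma \ref{lem: truncation}, it satisfies the assumptions of Lemma \ref{lem: linearization}, and $W_0(z^m)\le-\eps_m^2+C\eta_m$. Therefore, along a subsequence,
\begin{equation}\label{low modes}
\sum_{p\le n}(d-\gamma_p)c_p^2\ge1.
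\end{equation}
Since $|U^m-z^m|\le C\eta_m$, the limit \eqref{modes} holds also with $U^m$ in place of $z^m$. After a further extraction, one of the following cases occurs.

\emph{Case 1) $\tau_m/r_m\to s\in[1/e,1]$.} The condition $a((u^m)_{\tau_m})=0$ and \eqref{modes} give $c_p=0$ for all $p\le n$. This contradicts \eqref{low modes}.

\emph{Case 2) $\tau_m\le r_m/e$ for every $m$.} As $M=1$, we have $w(r_m/e)\le e^{2\delta}\eps_m^2$, while $w(r_m)=\eps_m^2$. By \eqref{drift},
\[
\|U^m_{1/e}-U^m\|^2\le\tfrac12\big(e^{2\delta}-1\big)\eps_m^2.
\]
Using \eqref{bessel}, \eqref{modes} and \eqref{low modes}, we deduce that
\[
\tfrac k2\big(e^{2\delta}-1\big)\ge\sum_{p\le n}\big(e^{d-\gamma_p}-1\big)^2c_p^2\ge b\sum_{p\le n}(d-\gamma_p)c_p^2\ge b.
\]
This contradicts \eqref{delta}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm: realization} and Corollary \ref{cor: range}}

\begin{proof}[Proof of Theorem \ref{thm: realization}]
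We enlarge $r_0$ so that the first bound in \eqref{close} implies $|\sigma|<\sigma_0$ whenever $R\ge r_0$. Fix $R>r_0$. For $|\sigma|\le\sigma_0$ and $u\in C(\overline{B_R};\R^k)$, let $\tilde u=\mathcal K(\sigma,u)$ be the solution of the linear problem
\[
\Delta\tilde u_i=\tilde u_i\sum_{j\ne i}u_j^2\quad\text{in $B_R$},\qquad\tilde u_R=g^\sigma\quad\text{on $\Sp$}.
\]
By the maximum principle, $\tilde u_i\ge0$ and $\sup|\tilde u|<L_R$, with $L_R$ independent of $(\sigma,u)$. By elliptic estimates, $\mathcal K$ is continuous and compact with values in $C(\overline{B_R};\R^k)$, and continuous with values in $H^1(B_R;\R^k)$.

On the set $\mathcal O:=\{|\sigma|<\sigma_0,\ \sup|u|<L_R\}$, consider
\[
\Phi_\tau(\sigma,u):=\Big(a\big(\mathcal K(\sigma,u)_\tau\big),\ u-\mathcal K(\sigma,u)\Big),\qquad\tau\in[r_0,R].
\]
This is a homotopy of compact perturbations of the identity, and its zeros solve \eqref{problem}. For $\tau=R$ the first entry is $A\sigma$. The homotopy $(A\sigma,u-t\mathcal K(\sigma,u))$, $t\in[0,1]$, has no zeros on $\pa\mathcal O$. Hence
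\[
\deg(\Phi_R,\mathcal O,0)=\sgn\det A\ne0.
\]
By the Leray--Schauder continuation theorem \cite{Ma}, there is a connected set $\mathcal C\subset[r_0,R]\times\overline{\mathcal O}$ of zeros which meets $\{\tau=R\}$, and also meets either $\{\tau=r_0\}$ or $[r_0,R]\times\pa\mathcal O$.

The function $M$ is continuous on $\mathcal C$. By Proposition \ref{prop: a priori}, it is less than $1$ where $\tau=R$ and never equals $1$. So $M<1$ on $\mathcal C$. Then $|\sigma|<\sigma_0$ on $\mathcal C$ by \eqref{close}, and $\mathcal C$ does not meet $[r_0,R]\times\pa\mathcal O$. Thus it contains a point with $\tau=r_0$.

We have found, for every $R>r_0$, a solution $u^R$ of \eqref{system} in $B_R$ with
\[
\|(u^R)_r-v\|\le Cr^{-\delta}\qquad\text{for $r_0\le r\le R$},
\]
where $r_0$ and $C$ do not depend on $R$. By subharmonicity and interior estimates, a subsequence converges in $C^2_\loc(\R^N)$ as $R\to+\infty$. The limit $u$ is an entire solution and satisfies the same bound for all $r\ge r_0$. Lemma \ref{lem: pointwise} gives \eqref{asymptotic}.

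If $v_i\not\equiv0$, then $u_i\not\equiv0$ by \eqref{asymptotic}, and so $u_i>0$. If $v_i\equiv0$, then $u^R_i$ has zero boundary values for every $R$, and so $u_i\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: range}]
Point ($i$) follows from Theorems \ref{thm: ST} and \ref{thm: realization}. Point ($ii$) holds because $(\Psi^+,\Psi^-)$ is a full profile.

In the plane, every growth rate is a half-integer not smaller than $k/2$, by \cite[Theorems 1.4 and 1.7]{ST}. Conversely, let $m\ge k\ge3$. The $m$ nodal sectors of $r^{m/2}|\sin(m\theta/2)|$ can be coloured with at most three colours, so that adjacent sectors have different colours. By giving new colours, one at a time, to sectors whose colour is repeated, we can use exactly $k$ colours. Let $v_i$ be the restriction of the function to the sectors of colour $i$. The differential inequalities hold away from the origin, and the origin is removable because $v$ is locally Lipschitz. So $v$ is a full profile of degree $m/2$.
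\end{proof}

\section{Solutions with minimal growth}\label{sec: minimal}

From now on $d=d_k$, so that $\lambda=\mathcal L_k(\Sp^{N-1})$.

\subsection{An optimal partition problem in the ball}

The next lemma extends the defining property of $d_k$ from homogeneous maps to arbitrary ones.

\begin{lemma}\label{lem: ball}
If $z:\overline{B_1}\to\Sigma$ is Lipschitz, then $\max_iW_0(z_i)\ge0$.
\end{lemma}

\begin{proof}
Assume that $W_0(z_i)<0$ for all $i$. Since a point has zero capacity, we can multiply $z$ by a cut-off function and suppose that it vanishes near $0$. Let $y(t,\theta):=e^{-dt}z(e^t\theta)$, and consider the probability measure $d\pi:=\kappa e^{\kappa t}dt$ on $(-\infty,0)$. A change of variables and an integration by parts in $t$ give
\begin{equation}\label{cylinder}
\kappa W_0(z_i)=\int\!\!\int_\Sp\big(|\pa_ty_i|^2+|\nabla_\theta y_i|^2-\lambda y_i^2\big)\,d\pi.
\end{equation}
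For a bounded Lipschitz function $\ell$ of $t$, with values in $\R^2$, we have
\[
\int|\ell-\ell(0)|^2d\pi=-\frac2\kappa\int(\ell-\ell(0))\cdot\ell'\,d\pi.
\]
We apply the Cauchy--Schwarz inequality. Since $\kappa^2/4\ge\lambda$ and the mean minimizes the quadratic deviation, we obtain
\begin{equation}\label{poincare}
\lambda\Big(\int|\ell|^2d\pi-\Big|\int\ell\,d\pi\Big|^2\Big)\le\int|\ell'|^2d\pi.
\end{equation}

For $s$ in the simplex $\{s_i\ge0,\ \sum_is_i=1\}$, define on $\Sp$
\[
m_i:=s_i\int y_i\,d\pi,\qquad f^s_i:=(\hat m_i)^+.
\]
The map $f^s$ is Lipschitz, and it is $\Sigma$-valued because $\hat m_i+\hat m_j\le0$ for $i\ne j$. It depends continuously on $s$ in $H^1(\Sp)$, and $f_i^s=0$ if $s_i=0$. Jensen's inequality and the segregation of $y$ give
\[
|\nabla_\theta f^s|^2\le\int\sum_is_i^2|\nabla_\theta y_i|^2d\pi\qquad\text{a.e. on $\Sp$}.
\]
For each $\theta$ there are unit vectors $\xi_i\in\R^2$ such that $|\sum_im_i\xi_i|=|f^s|$. Indeed, if $\hat m_i>0$ for some $i$, we take $\xi_j=-\xi_i$ for $j\ne i$. Otherwise the $m_i$ are the side lengths of a closed, possibly degenerate, polygon. We apply \eqref{poincare} to $\ell=\sum_is_iy_i\xi_i$, and use again the segregation of $y$:
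\[
-\lambda|f^s|^2\le\int\sum_is_i^2\big(|\pa_ty_i|^2-\lambda y_i^2\big)d\pi.
\]
We add the last two inequalities and integrate over $\Sp$. By \eqref{cylinder},
\[
\sum_iF(f_i^s)\le\kappa\sum_is_i^2W_0(z_i)\le-k\eps
\]
for some $\eps>0$ independent of $s$.

Hence every $s$ belongs to one of the closed sets $C_i:=\{s:F(f^s_i)\le-\eps\}$, and necessarily $s_i>0$ for that index. By the Knaster--Kuratowski--Mazurkiewicz lemma, the sets $C_i$ have a common point $s$. For this $s$, each of the $k$ disjoint open sets $\{f^s_i>0\}$ has a connected component with first eigenvalue less than $\lambda$. This contradicts the definition of $\mathcal L_k(\Sp^{N-1})$.
\end{proof}

\subsection{Decay of the frequency gap}

Let $u$ be a positive solution with growth rate $d=d_k$. We put
\[
q(r):=\|u_r\|^2=\frac{H(r)}{r^{2d}},\qquad U^r:=\frac{u_r}{q(r)^{1/2}},\qquad\Theta(r):=\|\pa_\nu U^r-dU^r\|,
\]
and
\[
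G(r):=d-\mathcal N(r)=w(r)/q(r).
\]
Then $G\ge0$ and $G(r)\to0$ as $r\to+\infty$. The maps $U^r$ form the blow-down family. They solve \eqref{beta system} with $\beta=r^2H(r)\ge H(1)r^2$ for $r\ge1$, and $W_\beta(U^r)=-G(r)$. By Theorem \ref{thm: ST} and Lemma \ref{lem: overlap}, for large $r$ they are uniformly bounded in $B_4$ and have overlap at most $\eta(r):=Cr^{-2\alpha}$ in $\overline{B_2}$.

\begin{proposition}\label{prop: gap}
There is $C>0$ such that $G(r)\le C\big(\Theta(r)^2+\eta(r)\big)$ for all large $r$.
\end{proposition}

\begin{proof}
Otherwise $G/(\Theta^2+\eta)\to+\infty$ along a sequence $r_m\to+\infty$. In particular $\Theta(r_m)\to0$. By Theorem \ref{thm: ST} we may assume that $U:=U^{r_m}$ converges in $H^1_\loc$ to a full profile $v$. We omit the index $m$. Let $z$ be the truncation of $U$ at level $\eta$. By Lemma \ref{lem: truncation} with $\rho=2$, we have $z\to v$ in $H^1(B_1)$ and
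\begin{equation}\label{sum W}
\sum_lW_0(z_l)=-G+O(\eta).
\end{equation}
Testing the $l$-th equation with $U_l$ and using the same lemma, we get
\begin{equation}\label{single W}
W_0(z_l)=\int_\Sp U_l(\pa_\nu U_l-dU_l)+O(\eta)=O(\Theta+\eta).
\end{equation}

We now deform $z$ so that these $k$ numbers become almost equal. For $X\in C_c^\infty(B_1;\R^N)$, let $I(z,X)\in\R^k$ have entries $I_l(z,X):=\int T(\nabla z_l):DX$. If $X$ is small in $C^1$, the Lipschitz map $z^X:=z\circ(\mathrm{id}+X)^{-1}$ satisfies
\begin{equation}\label{expansion}
W_0(z^X_l)=W_0(z_l)+I_l(z,X)+O(\|X\|_{C^1}^2),
\end{equation}
uniformly in $m$. If $X$ is supported in a chart around a point of $\Gamma_{ij}$, then by \eqref{stress}
\[
I_i(v,X)=-I_j(v,X)=-\int_{\Gamma_{ij}}|\nabla h|^2X\cdot\nu,\qquad I_l(v,X)=0\quad(l\ne i,j),
\]
where $\nu$ is the outer normal to $\Omega_i$.

The set $B_1\setminus\mathcal S$ is connected, since $\mathcal H^{N-1}(\mathcal S)=0$. As $v$ is full, the graph on $\{1,\dots,k\}$ whose edges are the pairs with $\Gamma_{ij}\ne\emptyset$ is connected too. Using a spanning tree, we find fields $X_1,\dots,X_{k-1}$ such that the vectors $I(v,X_p)$ and $(1,\dots,1)$ form a basis of $\R^k$.

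Since $I(z,X_p)\to I(v,X_p)$, for large $m$ we can solve the linear system
\[
W_0(z_l)+\sum_p\xi_pI_l(z,X_p)=\Lambda,\qquad l=1,\dots,k,
\]
in the unknowns $\xi\in\R^{k-1}$ and $\Lambda\in\R$. By \eqref{single W}, $|\xi|\le C(\Theta+\eta)$. By Lemma \ref{lem: truncation}, $\sum_lI_l(z,X_p)=O(\eta)$. So, summing the equations and using \eqref{sum W}, we find $k\Lambda=-G+O(\eta)$. Finally, with $X=\sum_p\xi_pX_p$, Lemma \ref{lem: ball} and \eqref{expansion} give
\[
0\le\max_lW_0(z_l^X)\le\Lambda+C|\xi|^2\le-\frac Gk+C(\Theta^2+\eta).
\]
This contradicts the choice of $r_m$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm: minimal} and \ref{thm: sharp}}

\begin{proof}[Proof of Theorem \ref{thm: minimal}]
We use the variable $t=\log r$, and a prime denotes the derivative in $t$. Testing the system with $U^r$, we get
\begin{equation}\label{log q}
(\log q)'=2\int_\Sp U^r\cdot(\pa_\nu U^r-dU^r)=-2G+2\beta\int_{B_1}P(U^r).
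\end{equation}
By \eqref{weiss}, $w'\le-2q\Theta^2$. Therefore
\[
G'=\frac{w'}q-G(\log q)'\le-2\Theta^2+2G^2.
\]
Since $G\to0$, Proposition \ref{prop: gap} yields $G'\le-cG+Ce^{-2\alpha t}$ for large $t$, with $c>0$. Thus $G(r)\le Cr^{-2\delta}$ for some $\delta>0$.

The last term in \eqref{log q} is $O(\eta)$ by Lemma \ref{lem: truncation}. So $(\log q)'$ is integrable at $+\infty$, and $q$ has a finite and positive limit. It follows that $0\le w(r)\le Cr^{-2\delta}$ for large $r$. By \eqref{summed drift}, $u_r$ converges in $L^2(\Sp)$ to some $g\ne0$, and $\|u_r-g\|\le Cr^{-\delta}$.

The map $v:=r^dg$ is a positive multiple of a blow-down limit of $u$. By Theorem \ref{thm: ST}, it is a full profile whose positivity sets form an optimal partition. Lemma \ref{lem: pointwise} gives \eqref{asymptotic}.

For the converse, we apply Theorem \ref{thm: realization} to the full profile given by Theorem \ref{thm: partitions}.
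\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sharp}]
Optimal partitions exist, so ($i$) follows from the second part of Theorem \ref{thm: minimal}. For ($ii$), recall that $\mathcal N(+\infty)\ge d_k$. If equality holds, then $H(r)/r^{2d_k}$ has a positive limit by Theorem \ref{thm: minimal}. Otherwise $\mathcal N(r_0)>d_k$ for some $r_0$, and $H(r)/r^{2d_k}\to+\infty$ by Theorem \ref{thm: ST}.
\end{proof}

\end{document}
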